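\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\mR}{\mathbb R}
\newcommand{\mT}{\mathbb T}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\BB}{{\cal B}}
\newcommand{\EE}{{\cal E}}
\newcommand{\NN}{{\cal N}}
\newcommand{\UU}{{\cal U}}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\par\medskip}

\begin{document}

\title{Chaotic trajectories near double resonances of analytic near-integrable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arnold, Kozlov and Neishtadt conjectured that in a generic analytic near-integrable system with at least three degrees of freedom the complement of the invariant tori has measure of order $\eps$. We prove the lower bound, up to a logarithmic factor, for analytic symplectic maps of dimension at least four. For almost every perturbation in an open dense set, and for all small $\eps>0$, trajectories with a positive Lyapunov exponent fill a set of measure at least $c\,\eps|\ln\eps|^{-6}$. In particular, the metric entropy is positive.

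We also show that for almost every analytic perturbation the mean finite-time Lyapunov exponent converges at a power rate, uniformly in $\eps$.
\end{abstract}

\section{Regular and chaotic trajectories}

Let $M=\mT^d\times\mT^d$, $\mT=\mR/2\pi\mZ$, and let $\mu$ be the normalized Lebesgue measure on $M$. We study the symplectic map $f:(y,x)\mapsto(y_+,x_+)$,
\begin{equation}\label{map}
 y_+=y-\eps V'_x(y_+,x),\qquad x_+=x+y_++\eps V'_y(y_+,x),
\end{equation}
where $V$ is real-analytic on $M$ and $\eps$ is small. It is a Poincar\'e map of an analytic near-integrable Hamiltonian system with $d+1$ degrees of freedom \cite{KP}. For $d=2$ and $V=V(x)$, Medvedev, Neishtadt and Treschev \cite{MNT} computed trajectories with random initial conditions and found chaotic motions as well as several kinds of tori. Our question is how often the chaotic motions occur.

Put
$$
 \chi(z)=\limsup_{n\to\infty}\frac1n\ln\|Df^n(z)\|,\qquad
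 \Lambda_n=\frac1n\int\ln\|Df^n\|\,d\mu,\qquad
 \Lambda=\int\chi\,d\mu .
$$
By subadditivity $\Lambda=\lim\Lambda_n=\inf\Lambda_n$. By Pesin's formula \cite{Pe} the metric entropy satisfies $h_\mu(f)\ge\Lambda$.

On a $C^1$ invariant Lagrangian torus with quasi-periodic dynamics we have $\chi=0$: the derivatives are bounded along the torus and act on the normal bundle by duality. So the {\it chaotic set} $\{\chi>0\}$ misses all such tori, whatever their origin or shape. What is known about these tori depends on the multiplicity of the resonance.
\medskip

{\bf No resonance}. The ordinary KAM tori leave out a set of measure $O(\sqrt\eps)$, see \cite{AKN}.
\medskip

{\bf Single resonance}. Most of the remainder is filled with the oscillatory tori constructed in \cite{MNT}. Biasco and Chierchia \cite{BC} followed these tori up to the separatrices. For generic analytic natural systems they proved that the set outside all tori has measure $O(\eps|\ln\eps|^{C})$. See \cite{BBCZ} for convex Hamiltonians.
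\medskip

{\bf Double resonance}. Here a domain of measure of order $\eps$ is governed by an averaged system without a small parameter. On this ground Arnold, Kozlov and Neishtadt \cite[p.~285]{AKN} conjectured that, with three or more degrees of freedom, the set outside all tori generically has measure of order $\eps$.
\medskip

The lower bound in this conjecture does not follow from horseshoes, which have measure zero. Nor does it follow from averaging, which is valid for a finite time only. We know of no earlier proof that the measure is even positive for a generic analytic perturbation.

Positive entropy has been obtained for special smooth perturbations \cite{BT,Ch}, and for the large-parameter standard map with noise renewed at each step \cite{BXY}. It was recently proved for the large-parameter standard map itself \cite{OAI,Sl}. We share with the last two papers the plan of comparing $\Lambda_n$ at successive scales, but use none of their estimates.

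\section{The chaotic set at a double resonance}

Fix $s>0$. Let ${\cal A}$ be the Banach space of real functions $V=\sum V^ke^{i\langle k,w\rangle}$ on $M$ with
$$
 \|V\|=\sum|V^k|e^{s|k|}<\infty,\qquad |k|=|k_1|+\dots+|k_{2d}|.
$$
Take any $V_0\in{\cal A}$. Add to its real Fourier coefficients independent centered Gaussian variables with standard deviations $\sigma_k$ such that
\begin{equation}\label{gauss}
 \sum\sigma_ke^{s|k|}<\infty,\qquad \sigma_k\ge e^{-s'(|k|+1)}\quad\mbox{for some }s'.
\end{equation}
For example, $\sigma_k=e^{-2s|k|}$. We obtain a measure $\gamma$ on ${\cal A}$, positive on non-empty open sets. ``Almost every'' refers to any such $\gamma$. Since $V_0$ is arbitrary, the exceptional sets below are also negligible in the sense of prevalence.

\begin{theo}\label{main}
Let $d\ge2$. There is an open dense set $\UU\subset{\cal A}$ with the following property. For almost every $V\in\UU$ there is $c>0$ such that for all $0<\eps<c$
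$$
 \mu\{\chi>0\}\ge\frac{c\,\eps}{|\ln\eps|^{6}},\qquad
 h_\mu(f)\ge\frac{c\,\eps^{3/2}}{|\ln\eps|^{6}} .
$$
\end{theo}

The perturbation $V$ is chosen once, independently of time and of $\eps$. Theorem \ref{main} is a combination of two results. In the first one, $c_0=c_0(d,s)>0$ is a small constant which ensures that (\ref{map}) defines a diffeomorphism for $\eps\|V\|<2c_0$.

\begin{theo}\label{rate}
Let $d\ge1$. There is $\beta=\beta(d,s,s')\in(0,1)$ such that for almost every $V\in{\cal A}$ and all $n\ge n_0(V)$
$$
 0\le\Lambda_n-\Lambda\le n^{-\beta}\qquad\mbox{whenever}\quad 1/n\le\eps\le1,\quad \eps\|V\|<c_0 .
$$
In particular, $\Lambda$ depends continuously on $\eps$.
\end{theo}

\begin{theo}\label{finite}
Let $d\ge2$. There is an open dense set $\UU\subset{\cal A}$ such that for every $V\in\UU$ and $B\ge1$ there is $c>0$ with
$$
 \Lambda_n\ge c\,\eps^{3/2}|\ln\eps|^{-6}\qquad\mbox{for}\quad 0<\eps<c,\quad n=\lceil\eps^{-B}\rceil .
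$$
\end{theo}

Indeed, taking $B=2/\beta$ we get $\Lambda\ge c\,\eps^{3/2}|\ln\eps|^{-6}-\eps^2$. In the norm $|\delta x|+|\delta y|/\sqrt\eps$ we have $\|Df\|\le1+C\sqrt\eps$, so $\chi\le C\sqrt\eps$ everywhere. Both estimates of Theorem \ref{main} follow.

\begin{rem}
Theorem \ref{main} gives the conjectured power of $\eps$, but we do not remove the logarithm. The proof uses that (\ref{map}) is linear in $V$ and that $V$ may depend on both $y$ and $x$. We do not prove the analogous statement for Gaussian measures on potentials $V(x)$, or on Hamiltonians of flows. We do not claim that $\UU$ has full measure.
\end{rem}

The idea of Theorem \ref{rate} is to vary $Df$ at one point of a trajectory while keeping the other $n$ steps fixed. Interpolation along a trajectory was used by Kaloshin and Hunt \cite{KH}. In the analytic class its direct form produces an effect of size at best $e^{-cn}$, which is too small for us. We show that a typical expanding trajectory admits an effect of size $e^{-Cn^{0.9}}$. For this we combine the polynomial method \cite{Gu} with a volume estimate in the manner of Yomdin \cite{Yo}.

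For Theorem \ref{finite} we use the focusing caps of Donnay, Burns and Gerber \cite{Do,BuG} and invariant cones \cite{Wo}. As in \cite{Pr,Li}, an elliptic island is born inside a hyperbolic region. Its separatrix splits by an exponentially small amount, so hyperbolicity lasts for a very long time.

\section{Preliminaries}

The proof of Theorem \ref{rate} uses the following conventions and facts.
\begin{itemize}
\item $c$ and $C$ denote positive constants, possibly different in different places. In this proof they depend only on $d,s,s'$, and $n$ is large.

\item $U=\eps V$, $\gamma_\eps$ is the distribution of $U$, and $\BB_j=\{\|U\|<jc_0\}$, $j=1,2$.

\item We embed $M$ in $[-1,1]^{4d}$ by the cosines and sines of the angles. The {\it complexity} of a semialgebraic set or map is a bound for the number and the degrees of the defining polynomials. In a bounded number of variables, quantifier elimination and cell decomposition increase it at most polynomially \cite{BPR}.

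\item Let $P$ be a polynomial of degree at most $D$, algebraic on a fixed cube or ball or trigonometric on a torus, with $\max|P|=1$. The Remez inequality \cite{BrG} gives
\begin{equation}\label{remez}
 \mbox{meas}\,\{|P|\le\tau^D\}\le C\tau^{c},\qquad 0<\tau<1.
\end{equation}
\end{itemize}

Let $U\in\BB_2$ and $z_j=(y_j,x_j)=f^j(z)$. We call $w_j=(y_{j+1},x_j)$ the {\it nodes} of the trajectory. Equations (\ref{map}) read
$$
 U'(w_j)=g(z_j,z_{j+1}),\qquad g=(x_{j+1}-x_j-y_{j+1},\ y_j-y_{j+1}).
$$
The maps $w_j\mapsto z_j$, $w_j\mapsto z_{j+1}$ and $F:w_j\mapsto w_{j+1}$ are diffeomorphisms. They and their inverses are analytic in a fixed complex neighborhood of $M$, with uniform bounds.

The matrix $Df(z_j)={\cal T}(S_j)$ depends only on the Hessian $S_j=U''(w_j)$, which lies in a small ball $|S|\le c_1$. The map ${\cal T}$ is a local diffeomorphism from symmetric to symplectic matrices. If $\Delta(S)=\det(I+U''_{xy})\in[1/2,2]$, then $\Delta(S){\cal T}(S)$ is a polynomial in $S$ of degree at most $d+1$.

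Finally, put $G(i,j)=\ln\|Df^{j-i}(z_i)\|$. A symplectic matrix and its inverse have the same Euclidean operator norm. Hence $G$ is a pseudometric on $\mZ$, and $G(i,j)\le C|i-j|$.

\section{Free nodes}

We say that a point $w$ is {\it $t$-free} from a finite set $X\subset M$ if there is a real trigonometric polynomial $P$ with
$$
 \deg P\le t,\qquad \max|P|\le1,\qquad P|_X=0,\qquad |P(w)|\ge e^{-t}.
$$
Multiplication of polynomials shows that the numbers $t$ add up when we take a union of sets $X$. If $|w-w'|\ge e^{-D}$, $D\ge0$, then $w$ is $(2D+C)$-free from $w'$: take $P=\frac1{4d}\sum_a(1-\cos(w_a-w'_a))$.

Put $t_0=n^{0.8}$. The first proposition says that after a free node there is neither a very close return nor a large loss of growth.

\begin{prop}\label{random}
There is a constant $C_0$ with the following property. Let $1/n\le\eps\le1$. For all $U\in\BB_1$ outside a set of $\gamma_\eps$-measure $\exp(-n^{6/5})$, all $z$ outside a set of measure $1/n$, and all integers $t\in[t_0,n]$:

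{\rm(R)} if $0\le j<i<n$ and $w_i$ is $t$-free from $w_{j+1},\dots,w_{i-1}$, then $|w_i-w_j|\ge e^{-C_0t}$;

{\rm(G)} if $0\le i<l\le n$ and $w_i$ is $t$-free from the other nodes $w_j$, $0\le j<l$, then
$$
 G(0,l)\ge G(0,i)+G(i+1,l)-C_0t .
$$
\end{prop}

Fix $A\ge2$ such that $3C_0\sum_{i\ge2}i^{-A}\le1/2$, and put
$$
 \kappa=\frac1{1000(A+1)},\qquad L=\lfloor n^{1-\kappa}\rfloor,\qquad b=n^{0.26}.
$$
A {\it block} is an integer interval $[j,j+L)\subset[0,n)$. It is {\it steep} if $G(j,j+L)\ge n^{1-2\kappa}$.

Join two indices $i,j\in[0,n)$ by an edge if $|w_i-w_j|\le e^{-3b}$. The components of this graph are the {\it clusters}. A cluster is {\it regular} if it has at most $n^{9\kappa}$ elements and each of its nodes is $t_0$-free from the set of nodes outside the cluster.

\begin{prop}\label{steep}
For every $U\in\BB_1$ and all $z$ outside a set of measure $1/n$, every steep block meets a regular cluster.
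\end{prop}

\begin{prop}\label{cluster}
If {\rm(R)} holds, then every node of a regular cluster is $n^{0.9}$-free from all the other nodes $w_j$, $0\le j<n$.
\end{prop}

\section{Passage to infinite time}

Here we prove Theorem \ref{rate}. Let $N$ be large, $n=N\lfloor N^{\kappa/2}\rfloor$, and $1/N\le\eps\le1$. Suppose that $U$ and $z$ are not exceptional in Propositions \ref{random} and \ref{steep}. We claim that for $j=N,2N,\dots,n-N$
\begin{equation}\label{add}
 G(0,j+N)\ge G(0,j)+G(j,j+N)-CN^{1-\kappa/2}.
\end{equation}

Cut $[j,j+N)$ into consecutive blocks and a remainder shorter than $L$. The non-steep blocks, together with any one interval of length at most $L$, contribute at most
$$
 2n^{-\kappa}N+CL\le CN^{1-\kappa/2}
$$
to the growth. If no block is steep, this bounds $G(j,j+N)$, and (\ref{add}) follows from the triangle inequality.

Otherwise the first steep block contains an index $i$ such that $w_i$ is $n^{0.9}$-free from all the other nodes. Then $G(j,i)$ and $G(j,i+1)$ are at most $CN^{1-\kappa/2}$. Now (\ref{add}) follows from (G) with $l=j+N$ and the triangle inequality.

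Summing (\ref{add}) over $j$ and integrating over $z$, we get
\begin{equation}\label{scale}
 \Lambda_n\ge\Lambda_N-CN^{-\kappa/2}
\end{equation}
for all $U\in\BB_1$ outside a set of $\gamma_\eps$-measure $\exp(-n^{6/5})$.

The functions $\Lambda_N$ and $\Lambda_n$ are $e^{Cn}$-Lipschitz on $\BB_1$. So, after increasing $C$ in (\ref{scale}), it is enough to have this inequality for $\eps$ in a grid of $e^{C'n}$ points starting at $1/N$. The series $\sum_N\exp(C'n-n^{6/5})$ converges. By the Borel--Cantelli lemma, for almost every $V$ and all large $N$, inequality (\ref{scale}) holds for all $\eps\in[1/N,1]$ with $\eps\|V\|<c_0$.

Iterating the step $N\mapsto n$ gives $\Lambda\ge\Lambda_N-CN^{-\kappa/2}$. This proves Theorem \ref{rate} with $\beta=\kappa/3$. \qed

\section{The averaged system}

We turn to Theorem \ref{finite}. First we describe the system with two degrees of freedom that will appear at a double resonance.

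By Lemma \ref{metric} there is a smooth metric $e^{2u(q)}|dq|^2$ on $\mT^2$ with the following properties. In a disc it is rotationally symmetric and has the form $dr^2+\ph^2(r)\,d\theta^2$, $r\le r_3$, where $r_3>0$ and $\theta$ is the polar angle. Moreover,
\begin{equation}\label{cap}
 \ph'=(1-\ph^2)^{2/3}\ \mbox{ for }r\le0,\qquad \ph=1+\tfrac4{27}r^3+O(r^4),
\end{equation}
and $\ph$ is analytic near $0$. The curvature $K_u$ is negative outside the {\it cap} $\{r\le0\}$. In particular, $\ph',\ph''>0$ on $(0,r_3]$.

Put
$$
 H^0=\tfrac12|p|^2-\tfrac12e^{2u(q)}.
$$
On the level $H^0=0$ its flow is a time change of the geodesic flow. Let $\Omega$ be a compact neighborhood of this level. Fix $0<r_1<r_2<r_3$ and let $\Omega_j$ be the part of $\Omega$ over the complement of the disc $\{r<r_j\}$.

For a Hamiltonian $H$ near $H^0$, the linearized flow acts on the planes $\ker dH/\mR X_H$, where $X_H$ is the Hamiltonian vector field. It preserves their symplectic area. On the level $H^0=0$ these planes have the Jacobi coordinates $(J,J')$. Extend them to symplectic coordinates depending smoothly on the point and on $H$, and put
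$$
 Q=JJ',\qquad |v|^2=J^2+J'^2 .
$$
Along geodesics $\dot Q=J'^2-K_uJ^2$. Hence for $H$ near $H^0$ and small energies
\begin{equation}\label{Qdot}
 \dot Q\ge c|v|^2\quad\mbox{in }\Omega_1 .
\end{equation}

\begin{prop}\label{flow}
There are a neighborhood $\NN$ of $H^0$ in $C^{10}(\Omega)$ and Lipschitz functions $h^\pm:\NN\to\mR$, which vanish at $H^0$ and coincide for $H$ even in $p$, with the following property.

Let $H\in\NN$ be analytic and bounded by $B_0$ in the complex $1/B_0$-neighborhood of $\Omega$. There is $c=c(B_0)\in(0,1)$ such that, if $0<\ell<c$ and both numbers $h^\pm(H)-h$ lie in $[\ell^4,4\ell^4]$, then for all $z\in\Omega_2\cap\{H=h\}$ outside a set of Liouville measure $e^{-c/\ell}$:

{\rm(a)} the first time $\tau\ge1$ at which the trajectory of $z$ is in $\Omega_3$ does not exceed $1/(c\ell^2)$;

{\rm(b)} the linearized flow satisfies $Q(v_\tau)\ge Q(v_0)+c|v_\tau|^2$ whenever $Q(v_0)\ge0$.
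\end{prop}

\section{Growth during a finite time}

Here we prove Theorem \ref{finite}. Constants may now depend on $V$ and $B$.
\medskip

{\bf (a) The set $\UU$}. Write $x=(x',x'')$, $y=(y',y'')$, where $x',y'$ are two-dimensional. For $d=2$ the variables $x'',y''$ are absent. For an integer $m\ge1$ put
$$
 k^1=(m,1),\qquad k^2=(-1,m),\qquad y^*=\frac{2\pi(1,-m)}{m^2+1}.
$$
The vectors $k\in\mZ^2$ with $\langle k,y^*\rangle\in2\pi\mZ$ form the lattice generated by $k^1,k^2$. In the Fourier series of $V(y^*,y'',x)$ in $x$, keep only the harmonics $(k,0)$ with $k$ in this lattice. The result is a function $W_m(q,y'')$ of $q_j=\langle k^j,x'\rangle$.

Let $\UU$ consist of those $V$ for which
\begin{equation}\label{limit}
 \tfrac12|p|^2+\big(W_m(q,y'')-a_0\big)/a_1\in\NN
\end{equation}
for some $m$, $y''$, $a_0\in\mR$ and $a_1>0$. This set is open.

It is also dense. Approximate a given function by a trigonometric polynomial and take $m$ so large that its $W_m$ does not depend on $q$. Then add $a_1W(\langle k^1,x'\rangle,\langle k^2,x'\rangle)$, where $W$ is a trigonometric polynomial close to $-e^{2u}/2$ in $C^{10}$ and $a_1$ is arbitrarily small.

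Fix $V\in\UU$. Choose a small compact set ${\cal Y}$ of positive measure on which (\ref{limit}) holds and
$$
 \big|\langle k'',y''\rangle-2\pi j/(m^2+1)\big|\ge c|k''|^{-d},\qquad k''\in\mZ^{d-2}\setminus\{0\},\quad j\in\mZ .
$$

{\bf (b) Normal form}. By \cite{KP}, over a fixed ball in $y$ the map $f$ is the time-one map of a Hamiltonian $|y|^2/2+\eps H_1(y,x,t,\eps)$. Here $H_1$ is 1-periodic in $t$, and is analytic and uniformly bounded in a complex domain independent of $\eps$. Comparison of first order terms shows that, up to a function of $y$,
\begin{equation}\label{first}
 \int_0^1H_1(y,x+ty,t,\eps)\,dt=V(y,x)+O(\eps).
\end{equation}

We use the Normal Form Lemma of \cite{Po}. Suppose that on a set of actions all divisors of order at most $K$ outside a given module are at least $\alpha$ in modulus. Let $\varrho=c\alpha/K$ and $\eps\le c\alpha\varrho/K$. Then in the complex $\varrho$-neighborhood of this set an analytic near-identity symplectic change replaces the perturbation by the sum of three terms: its resonant harmonics of order at most $K$, a resonant term $O(\eps^2K/\alpha\varrho)$, and a remainder $O(e^{-cK})$.

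We apply it in the extended phase space to the set $\{y^*\}\times{\cal Y}$, with
$$
 K=\eps^{-1/(10d+10)},\qquad \alpha=cK^{-d},\qquad \varrho\asymp\eps^{1/10}.
$$
The change preserves $t$ and does not involve the conjugate momentum. Its derivative and the inverse derivative are bounded by a power of $1/\eps$. Introduce
$$
 q_1=\langle k^1,x'\rangle,\quad q_2=\langle k^2,x'\rangle+2\pi t,\quad
 y'=y^*+\sqrt{\frac{\eps a_1}{m^2+1}}\,(p_1k^1+p_2k^2).
$$
Dropping the remainder, we obtain the {\it truncated system}. In it $y''$ is constant and $x''$ is cyclic. The variables $(p,q)$ evolve in the slow time $t\sqrt{\eps a_1(m^2+1)}$ with a Hamiltonian $H(p,q,y'')$. By (\ref{first}), after subtracting a function of $y''$, this Hamiltonian differs from (\ref{limit}) by $O(\sqrt\eps)$ in a fixed complex domain.
\medskip

{\bf (c) Cones}. Put
$$
 \ell=c'/|\ln\eps|,\qquad \Xi=\exp(|\ln\eps|^3).
$$
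Over a slow time $O(\ell^{-2})$ the first and second derivatives of the truncated flow are at most $\Xi$. By Gronwall's inequality the true flow differs from it by at most $\Xi^{-10}$ in $C^1$. During $n=\lceil\eps^{-B}\rceil$ iterations, $H$ and $y''$ change by at most $\Xi^{-9}$.

Let $h^*(y'')$ be the common value of $h^\pm$ for the Hamiltonian (\ref{limit}). Then $h^\pm(H)=h^*+O(\sqrt\eps)$. Consider the initial conditions with
$$
 y''\in{\cal Y},\qquad (p,q)\in\Omega_2,\qquad 2\ell^4\le h^*-H\le3\ell^4 .
$$
They form a set of measure at least $c\eps\ell^4$. Their trajectories stay in the energy window of Proposition \ref{flow} for $n$ iterations.

Discard the initial conditions whose first $n$ iterates meet a point that is exceptional in that proposition. By invariance of $\mu$ we lose measure at most $Cne^{-c/\ell}$. This is less than $\eps^2$ if $c'$ is small.

Divide each remaining trajectory into stages. A stage starts at a point of $\Omega_2$ and lasts for the slow time $\tau$ given by Proposition \ref{flow}, rounded up to a whole number of iterations. It ends in $\Omega_2$ again.

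Write a tangent vector as $(v_1,v_2,v_3)$. Here $v_1=(\delta y'',\delta H)$, $v_2\in\ker dH/\mR X_H$, and $v_3$ consists of the components along $\partial/\partial x''$ and along the truncated vector field. The derivative of the truncated flow over a stage is triangular:
$$
 v_1\mapsto v_1,\qquad v_2\mapsto\tilde v_2+O(\Xi|v_1|),\qquad v_3\mapsto v_3+O(\Xi|v_1|+\Xi|v_2|),
$$
where $\tilde v_2$ is the image under the linearized flow of $H$.

With $c$ from Proposition \ref{flow}, consider the cone
$$
 Q(v_2)\ge\frac c2|v_2|^2,\qquad |v_1|\le\Xi^{-3}\sqrt{Q(v_2)},\qquad |v_3|\le\Xi^{3}\sqrt{Q(v_2)} .
$$
For a vector in it, Proposition \ref{flow}(b) gives, before the rounding,
$$
 Q(\tilde v_2)\ge c|\tilde v_2|^2,\qquad Q(\tilde v_2)\ge(1+c)Q(v_2).
$$
The rounding changes $\tilde v_2$ by a relative amount $O(\sqrt\eps)$. The other terms, including those due to the remainder, change $v_1,v_2,v_3$ by $O(\Xi^{-7})$, $O(\Xi^{-2})$, $O(\Xi)$ times $\sqrt{Q(v_2)}$, respectively. So the true derivative preserves the cone and multiplies $Q$ by at least $1+c/2$.

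There are at least $cn\sqrt\eps\,\ell^2$ complete stages. Therefore
$$
 \ln\|Df^n\|\ge cn\sqrt\eps\,\ell^2-C\ln\Xi
$$
on a set of measure at least $c\eps\ell^4$. Since $\ln\|Df^n\|\ge0$ everywhere, $\Lambda_n\ge c\,\eps^{3/2}\ell^6$. \qed

\section{Proofs}

\subsection{Proof of Proposition \ref{random}}

Fix $0\le i<l\le n$ and an integer $t\in[t_0,n]$. The {\it record} of a point $z$ is the sequence $(z_0,\dots,z_l;S_0,\dots,S_{l-1})$.

The {\it broken record} of a triple $(z,z',S)$, $|S|\le c_1$, is a sequence of the same form. In it $z_0,\dots,z_i$ is the trajectory starting at $z$, and $z_{i+1},\dots,z_l$ is the trajectory starting at $z'$. Further, $S_j=U''(w_j)$ for $j\ne i$, and $S_i=S$.

For a Borel set $\EE$ of such sequences, let $E_U$ be the set of points whose record is in $\EE$. Let $\Theta(\EE)$ be the supremum over $U\in\BB_2$ of the Lebesgue measure of the triples whose broken record is in $\EE$.

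\begin{lem}\label{break}
There is a constant $C_1$ with the following property. Suppose that in each element of $\EE$ the node $w_i$ is $t$-free from the other nodes, and that $\Theta(\EE)\le e^{-C_1t}$. Then
$$
 \gamma_\eps\{U\in\BB_1:\ \mu(E_U)>n^{-5}\}\le\exp(-n^{5/4}).
$$
\end{lem}

{\it Proof}. We estimate a high moment of $\mu(E_U)$. Put $\nu=\lceil n^{0.45}\rceil$, suppose that $\mu(E_U)>n^{-5}$, and choose $\nu$ independent uniform points in $E_U$. Call the $i$-th node of each trajectory {\it marked}. Almost surely all $\nu l$ nodes are distinct: each $f^j$, $j\ne0$, is analytic and acts non-trivially on homology, so periodic points form a null set.

Condition on all trajectories but one. By counting coefficients, their nodes are zeros of a trigonometric polynomial $P$ in two angles, of degree $D\le C\sqrt{\nu n}$, with $\max|P|=1$. The remaining marked node has density at most $Cn^5$. By (\ref{remez}), $|P|\ge n^{-CD}\ge e^{-t}$ at this node with probability at least $1-1/(2\nu)$. Hence
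\begin{equation}\label{tuples}
 \mu(E_U)^\nu\le2\mu^{\nu}(E^*_U),
\end{equation}
where $E^*_U\subset E_U^\nu$ is the set of tuples whose nodes are distinct and in which each marked node is $2t$-free from all the others.

Let $P$ be a polynomial which expresses this freeness for one marked node. Multiply $P^3$ by a suitable trigonometric polynomial of degree two. The product has any prescribed gradient and Hessian at this node, and zero gradient and Hessian at the others.

Summing over the marked nodes, we obtain a linear family of trigonometric polynomials $\psi_v$. The gradients and Hessians of $\psi_v$ vanish at the unmarked nodes and are given by $v$ at the marked ones. By Bernstein's inequality, (\ref{gauss}) and $\eps\ge1/n$,
\begin{equation}\label{psi}
 \max\big(\|\psi_v\|,\,|\psi_v|_{CM}\big)<e^{Ct}|v|_\infty,\qquad v\ne0,
\end{equation}
where $|\cdot|_{CM}$ is the Cameron--Martin norm of $\gamma_\eps$.

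Let ${\cal O}$ be the set of all $\nu$-tuples ${\bf z}$ of sequences $(z_0,\dots,z_l)$ that have distinct nodes and admit such a family. It is open, because at distinct points the 2-jets of a trigonometric polynomial can be corrected independently.

Let $\Phi\ge0$ be a continuous function of $\nu$ records, compactly supported over ${\cal O}$. Let $\omega$ be a smooth approximation to the delta function on $M$. Consider
\begin{equation}\label{moll}
 \int_{\BB_1}d\gamma_\eps(U)\int\Phi\ \prod\Delta(S_j)\,\omega\big(U'(w_j)-g(z_j,z_{j+1})\big)\,d{\bf z}.
\end{equation}
The product is over all $\nu l$ steps, and $S_j=U''(w_j)$. For fixed $z_j$, the argument of $\omega$ is a diffeomorphic function of $z_{j+1}$ with Jacobian $\pm\Delta(S_j)$. So, as $\omega$ concentrates, (\ref{moll}) tends to the integral of $\Phi$ over the true records.

Fix ${\bf z}\in{\cal O}$. For $\Psi\ge0$ and $|\psi|_{CM}\le1$, the Cameron--Martin formula and the inequality $\cosh\ge1$ give
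$$
 \int\Psi\,d\gamma_\eps\le\frac{e^{1/2}}2\int\big(\Psi(U+\psi)+\Psi(U-\psi)\big)\,d\gamma_\eps .
$$
Apply this to the integrand of (\ref{moll}), including the indicator of $\BB_1$. Take $\psi=\psi_v$ and average over the cube $|v|_\infty\le c_0e^{-Ct}$, with $C$ from (\ref{psi}).

If $U+\psi_v\in\BB_1$, then $U\in\BB_2$. The unmarked factors do not depend on $v$. Integration over the gradient components of $v$ removes the marked factors $\omega$. Integration over the Hessian components is bounded by Lebesgue integration over the marked Hessians in $|S|\le c_1$. The cube has volume at least $e^{-C\nu t}$.

Now integrate over ${\bf z}$ and let $\omega$ concentrate. We find that the integral of $\Phi$ over the true records, $U\in\BB_1$, is at most $e^{C_2\nu t}$ times its integral over the broken records, $U\in\BB_2$. This is an inequality between finite Borel measures over the open set ${\cal O}$, so it extends to Borel sets. Thus
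$$
 \int_{\BB_1}\mu^\nu(E^*_U)\,d\gamma_\eps\le\big(e^{C_2t}\Theta(\EE)\big)^\nu .
$$
Take $C_1=C_2+2$. By (\ref{tuples}) the probability in question is at most
$$
 2(n^5e^{-2t})^\nu\le e^{-\nu t}\le\exp(-n^{5/4}).
$$
\qed

We apply the lemma to two sets. In both we require that $w_i$ is $t$-free from the other nodes.

For the first set, $i=l-1$ and $|z_l-z_0|\le Ce^{-C_0t}$. In a broken record $z_l=z'$ is independent of $z_0$, so $\Theta\le Ce^{-C_0t}$. A failure of (R) for a pair $(j,i)$ puts the record of $z_{j+1}$, of length $i-j$, in this set.

The second set is defined by the failure of the inequality in (G). Let $T_-$ and $T_+$ be the products of the matrices ${\cal T}(S_j)$ over $j<i$ and over $j>i$. Their singular value decompositions give unit vectors $a_\pm$, independent of $S_i$, with
$$
 \|T_+{\cal T}(S_i)T_-\|\ge\|T_+\|\,\|T_-\|\,|\langle a_+,{\cal T}(S_i)a_-\rangle| .
$$
The polynomial $\Delta(S)\langle a_+,{\cal T}(S)a_-\rangle$ is not zero, since the vectors ${\cal T}(S)a_-$ fill an open set. By compactness its maximum modulus is bounded below uniformly in $a_\pm$. So (\ref{remez}) gives $\Theta\le Ce^{-cC_0t}$.

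For large $C_0$ the lemma applies to both sets. There are at most $2n^3$ choices of the indices and of $t$. Summing over them and using invariance of $\mu$ proves the proposition. \qed

\subsection{Proof of Proposition \ref{steep}}

Put $D=\lceil2n^{1/4}\rceil$. A {\it sample} is a subset of $[0,n)$ with $\lceil\sqrt n\rceil$ elements. For each sample and each pair of the $4d$ ambient coordinates, choose a polynomial in these two coordinates which vanishes at the nodes of the sample, has degree at most $D$, and has maximum modulus $1$ on $[-1,1]^2$. It exists by counting coefficients.

We say that the sample {\it misses} a node if one of its polynomials has modulus at least $e^{-b}$ there. A node is {\it captured} if fewer than half of all samples miss it.
\medskip

{\bf (a)} {\it A cluster with at most $n^{9\kappa}$ elements that contains a non-captured node $w$ is regular.}

Let $X$ be any set of at least $10\sqrt n$ indices. The size of its intersection with a random sample has mean at least $|X|/\sqrt n\ge10$, and variance at most the mean. By Chebyshev's inequality it is at least $|X|/(2\sqrt n)$ with probability at least $0.6$. So some sample with this property misses $w$.

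Start with the set $X$ of indices outside the cluster and remove such samples repeatedly. After $O(\sqrt n\ln n)$ steps fewer than $10\sqrt n$ indices remain.

Each removed sample supplies a polynomial of modulus at least $e^{-b}$ at $w$. The cluster has diameter at most $ne^{-3b}$, so the modulus is at least $e^{-2b}$ on the whole cluster. Each remaining node is at distance more than $e^{-3b}$ from the cluster. Hence each node of the cluster is $t$-free from all outside nodes, with $t=O(b\sqrt n\ln n)\le t_0$.
\medskip

{\bf (b)} {\it All nodes in non-regular clusters lie near a curve with a short description.}

Take $\lceil\log_2n\rceil+1$ independent random samples. A captured node is missed by all of them with probability less than $1/(2n)$. So we can fix them in such a way that each captured node is not missed by at least one.

Replace their polynomials by the nearest elements of a fixed $e^{-b}$-net in the unit sphere of the space of polynomials. There are at most $\exp(Cb\sqrt n\ln n)$ possible outcomes. Put $\delta=\exp(-n^{6\kappa})$. Since $D\ln(1/\delta)=o(b)$, Lemma \ref{thin} places all captured nodes within $C\delta$ of $O(\ln n)$ semialgebraic curves determined by the outcome.

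At most $n^{1-9\kappa}$ clusters have more than $n^{9\kappa}$ elements. Each lies within $2\delta$ of a point of a fixed $\delta$-net in $M$. Add these points to the curves. By (a), all nodes of non-regular clusters lie within $C\delta$ of the resulting set $\Gamma$.

The set $\Gamma$ is compact and semialgebraic, of dimension at most one and complexity at most $n^C$. It belongs to a family of at most $\exp(Cn^{1-3\kappa})$ sets, and this family does not depend on $z$.
\medskip

{\bf (c)} Fix $\Gamma$ in the family and the position of a block. By Lemmas \ref{curve} and \ref{tube}, the set of $z$ for which this block is steep and has all its nodes within $C\delta$ of $\Gamma$ has measure at most
$$
 \exp\big(Cn^{1-3\kappa}-\tfrac12n^{1-2\kappa}\big).
$$
The sum over all $\Gamma$ and all positions is less than $1/n$. \qed

\subsection{Proof of Proposition \ref{cluster}}

Let $j_1<\dots<j_k$ be the indices of the cluster, and put $D(a,a')=-\ln|w_{j_a}-w_{j_{a'}}|$. We prove by induction on $r=a'-a\ge1$ that
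\begin{equation}\label{depth}
 D(a,a')\le\phi(r),\qquad \phi(r)=4C_0r^At_0 .
\end{equation}
Suppose that this fails for a pair $(a,a')$ and holds for smaller $r$. Arrange the numbers $D(a'',a')$, $a<a''<a'$, in decreasing order: $D_1\ge\dots\ge D_{r-1}$.

Take the $i$ indices $a''$ with the largest values, together with $a$ and $a'$. Two consecutive indices among them differ by at most $r/(i+1)$. All the corresponding nodes lie within $\exp(-\min(D_i,D(a,a')))$ of $w_{j_{a'}}$. By the induction hypothesis
$$
 \min\big(D_i,D(a,a')\big)\le\phi\big(r/(i+1)\big)+1 .
$$
Since $D(a,a')>\phi(r)$, the minimum equals $D_i$.

Consequently $w_{j_{a'}}$ is $t$-free from all nodes with indices strictly between $j_a$ and $j_{a'}$, where
$$
 t=\Big\lceil t_0+\sum_{i=1}^{r-1}(2D_i+C)\Big\rceil\le2t_0+3\phi(r)\sum_{i\ge2}i^{-A}\le\frac{\phi(r)}{C_0}\le n .
$$
Now (R) gives $D(a,a')\le\phi(r)$, a contradiction. This proves (\ref{depth}).

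Hence each node of the cluster is $t$-free from all the other nodes, with
$$
 t=t_0+k(2\phi(k)+C)\le Cn^{0.8+9\kappa(A+1)}\le n^{0.9}.
$$
\qed

\subsection{Proof of Proposition \ref{flow}}

An area-preserving linear map that takes the cone $\{Q\ge0\}$ into itself does not decrease $Q$ on this cone. Indeed, up to sign its matrix has non-negative entries and determinant $1$. We say that the cone is preserved {\it strictly} if its non-zero vectors go to the interior. This is an open condition.

An {\it excursion} is a maximal arc of a trajectory in $\{r\le r_2\}$ that meets $\{r\le r_1\}$. In the collar $r_1\le r\le r_3$ we have $\ddot r>0$ whenever $|\dot r|$ is small. So trajectories stay in the collar for a bounded time, and after an excursion they go on to $r=r_3$. The interval $[0,\tau]$ thus contains a bounded number of excursions. Outside them (\ref{Qdot}) applies, in particular on a final interval of length $c$.

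It is therefore enough to prove the following: apart from the trajectories which meet a set of area $e^{-c/\ell}$ in a cross-section, every excursion lasts $O(\ell^{-2})$ and preserves the cone. The points that reach such a set within time $\ell^{-3}$ have measure $O(\ell^{-3}e^{-c/\ell})$.
\medskip

{\bf (a) Excursions of bounded duration}. Consider first the geodesic flow, with the Clairaut integral $p_\theta$. On a cross-section lying over a geodesic with arclength $\sigma$ and conjugate momentum $p_\sigma$, we have $Q=\delta\sigma\,\delta p_\sigma$. This applies to the circle $r=0$ and to the rays $\theta=\mbox{const}$.

For $|p_\theta|>1$ the excursion stays in negative curvature. For $0<p_\theta<1$ it crosses the cap. By (\ref{cap}) and the substitution $\ph^{-2}=1+(p_\theta^{-2}-1)\sigma$, the angle $\theta$ increases there by
$$
 2\int_{p_\theta}^1\frac{p_\theta\,d\ph}{\ph(1-\ph^2)^{2/3}\sqrt{\ph^2-p_\theta^2}}
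 =\int_0^1\Big(\sigma+\frac{p_\theta^2}{1-p_\theta^2}\Big)^{1/6}\frac{d\sigma}{\sigma^{2/3}\sqrt{1-\sigma}} .
$$
This is an increasing function of $p_\theta$, so the crossing does not decrease $Q=\delta\theta\,\delta p_\theta$. By symmetry and continuity the same holds for $-1<p_\theta\le0$.

On the rest of the excursion $\dot Q>0$. Thus the cone is preserved strictly for $|p_\theta|\ne1$. By compactness this persists for $H$ near $H^0$ and small $h$, outside any fixed neighborhood of the entering points with $p_\theta=\pm1$. We treat $p_\theta=1$; the other sign is the same.
\medskip

{\bf (b) The return map}. Use the section $\theta=0$ near the closed geodesic $r=0$, with the symplectic coordinates $(r,p_r)$. On the level $H^0=h$, with $\theta$ as time, the Hamiltonian is $-\sqrt{\ph^2(1-p_r^2)+2h|q|^2}$. Therefore
$$
 \frac{dr}{d\theta}=p_r+\dots,\qquad \frac{dp_r}{d\theta}=\tfrac49r^2+c_2h+\dots,\qquad c_2>0 .
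$$
So the equations for a fixed point of the return map with trace $2$ are non-degenerate in $(r,p_r,h)$. The implicit function theorem gives a solution for $H$ near $H^0$. Its energy is $h^+(H)$. The opposite orientation defines $h^-(H)$. For $H$ even in $p$, time reversal shows that $h^+=h^-$.

After an affine change close to the identity and a rescaling by positive constants, the return map becomes
\begin{equation}\label{cusp}
 \xi_+=\xi+\eta+O_4,\qquad \eta_+=\eta+\xi^2-E+O_5 .
\end{equation}
Here $E\asymp\ell^4$ is a positive multiple of $h^+(H)-h$. The variables $\xi,\eta,E$ have weights $2,3,4$, and $O_k$ denotes terms of weight at least $k$, with bounds uniform in $H$. On the section we follow the cone $\{\delta\xi\,\delta\eta\ge0\}$. For the geodesic flow it is $\{Q\ge0\}$.

Put $\zeta=\eta\xi^{-3/2}$ and, for a small constant $\xi_0$,
$$
 {\cal S}^\pm=\{2\sqrt E\le\xi\le\xi_0,\quad 1/2\le\pm\zeta\le1\}.
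$$
In these sectors all entries of the derivative of (\ref{cusp}) are positive, so the cone is preserved. Moreover,
$$
 \xi_+=\xi+\xi^{3/2}\big(\zeta+O(\xi^{1/2})\big),\qquad
 \zeta_+=\zeta+\xi^{1/2}\Big(1-\frac E{\xi^2}-\frac32\zeta^2+O(\xi^{1/2})\Big).
$$
Hence a trajectory leaves either sector in $O(1/\ell)$ steps. In ${\cal S}^-$ the coordinate $\xi$ decreases. From ${\cal S}^+$ the trajectory exits through $\xi=\xi_0$, with $1/2\le\zeta\le1$.

An entering geodesic with $p_\theta=1$ approaches the closed geodesic with $\zeta\to-\sqrt{2/3}$. So it reaches an interior point of ${\cal S}^-$ with $\xi<\xi_0/3$. A geodesic leaving ${\cal S}^+$ goes out to $r=r_2$. Both arcs have bounded duration and lie in negative curvature, so they preserve the cone strictly.

Once $\xi_0$ is fixed, these facts persist for nearby entering points and for $H\in\NN$, if $\NN$ is small. It remains to connect ${\cal S}^-$ with ${\cal S}^+$.
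\medskip

{\bf (c) The turn}. Let $\xi=\rho^2$ at the last point of the trajectory in ${\cal S}^-$. Divide $\xi,\eta,E$ by $\rho^2,\rho^3,\rho^4$. On bounded sets the map (\ref{cusp}) is then $O(\rho^2)$-close in $C^1$ to the time-$\rho$ map of
$$
 F_E=\eta^2/2-\xi^3/3+E\xi .
$$
The point becomes $(1,\zeta)$, and the rescaled pair $(\zeta,E)$ is $O(\rho)$-close to the compact set ${\cal K}$ of Lemma \ref{cubic}.

Fix a small neighborhood of the exceptional pair $(-1/\sqrt3,1/4)$ as in part (ii) of that lemma, and then take $\xi_0$ small. Outside this neighborhood, part (i) and compactness show that the trajectory enters ${\cal S}^+$ in $O(1/\rho)=O(1/\ell)$ steps, preserving the cone.

Inside this neighborhood, rescale with $\rho=(4E)^{1/4}\asymp\ell$ instead. Now we use analyticity. By \cite{Ne,BG}, an analytic symplectic map $O(\rho)$-close to the identity on a complex ball is $O(e^{-c/\rho})$-close, on a smaller ball, to the time-$\rho$ map of an analytic Hamiltonian $\widetilde F$. In our case $\widetilde F=F_{1/4}+O(\rho)$.

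Let $\Delta_0$ be the difference between the values of $\widetilde F$ at our point and at the saddle. Discard the points with $|\Delta_0|\le e^{-c'/\rho}$. Their area is $O(e^{-c'/\rho})$.

For the other points, Lemma \ref{cubic}(ii) takes the flow of $\widetilde F$ into ${\cal S}^+$ in a time $T\le Cc'/\rho$, and preserves the cone with a uniform margin. The corresponding $O(\rho^{-2})$ iterates of the map differ from the flow by $O(\rho^{-1}e^{CT-c/\rho})$ in $C^1$. For small $c'$ this tends to zero with $\ell$. So the same conclusion holds for the map. \qed

\section{Further technical statements}

In the first three lemmas $U\in\BB_1$, $\delta=\exp(-n^{6\kappa})$ and $\rho=\exp(-n^{3\kappa})$.

\subsection{Lemma on thin sets}

\begin{lem}\label{thin}
For $1\le a<a'\le4d$ let $P_{aa'}$ be a polynomial in two variables, of degree at most $D$, with maximum modulus $1$ on $[-1,1]^2$. If $0<\tau\le\delta^{CD}$, then the set
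$$
 \{u\in M:\ |P_{aa'}(u_a,u_{a'})|\le\tau\ \mbox{ for all }a<a'\}
$$
lies within $C\delta$ of a compact semialgebraic subset of $M$ of dimension at most one and complexity at most $(2D)^C$.
\end{lem}

{\it Proof}. By (\ref{remez}), the set $\{|P_{aa'}|\le\tau\}$ in the square has area less than $\delta^2/2$. So each of its points is within $\delta$ of the curve $P_{aa'}^2=\tau^2$.

Cut this curve at its singular points and at the isolated points of slope $\pm1$. It is then covered by $(2D)^C$ graphs of 1-Lipschitz semialgebraic functions of one coordinate or the other. Extend these functions to $[-1,1]$ by constants.

Thus, for a point $u$ of our set and each pair of coordinates, one coordinate is such a function of the other, up to $2\delta$. This orients the edges of the complete graph on the coordinates. Every tournament has a Hamiltonian path. Composing the functions along it, we see that $u$ is within $C\delta$ of one of $(2D)^C$ curves, each parametrized by a single coordinate.

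Project radially to $M$ the parts of these curves within distance $1/2$ of $M$. \qed

\subsection{Lemma on trajectories near a curve}

A {\it tube} is a set of the form $\{w:|F^jw-u_j|\le3\rho,\ 0\le j<L\}$, where $u_j\in M$.

\begin{lem}\label{curve}
Let $\Gamma\subset M$ be compact and semialgebraic, of dimension at most one and complexity at most $n^C$. The points $w$ such that $F^jw$ is within $C\delta$ of $\Gamma$ for $0\le j<L$ are covered by $\exp(Cn^{1-3\kappa})$ tubes.
\end{lem}

{\it Proof}. Truncating the Fourier series and projecting to $M$, approximate $F$ within $\delta$ by a semialgebraic map $\widetilde F$ of complexity $n^C$. For $u\in\Gamma$ let $\phi(u)$ be the lexicographically first point of $\Gamma$ nearest to $\widetilde F(u)$. Put
$$
 \Gamma'=\{u\in\Gamma:|\phi(u)-\widetilde F(u)|\le\sqrt\delta\}.
$$
Decompose $\Gamma$ into at most $n^C/\rho$ cells, which are vertices and open arcs ending at vertices. We require that each arc has diameter at most $\rho$, lies in $\Gamma'$ or is disjoint from it, and that $\phi$ is continuous on it. The arcs are open subsets of $\Gamma$.

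Let $l=\lfloor n^{5\kappa}\rfloor$, and let $w_0,\dots,w_l$ be a trajectory of $F$ within $C\delta$ of $\Gamma$. Take $u\in\Gamma$ nearest to $w_0$. By induction,
$$
 |\phi^ju-w_j|\le C^{j+1}\delta\quad(j\le l),\qquad \phi^ju\in\Gamma'\quad(j<l).
$$
Let $A_j$ be the cell containing $\phi^ju$. We claim that there is a point $u'$ with $\phi^ju'\in A_j$ for all $j\le l$, one of these iterates being within $\delta$ of a vertex.

If some $A_j$ is a vertex, take $u'=u$. Otherwise the points $u'\in A_0$ with $\phi^ju'\in A_j$, $j\le l$, form an open set. Let $u'$ tend to an end of a component of this set. There is a first $j$ for which $\phi^ju'$ does not converge to a point of $A_j$. Either $j=0$, or $\phi$ is continuous at the limit of $\phi^{j-1}u'$. In both cases $\phi^ju'$ converges to an end of $A_j$. This proves the claim.

Let $u_*$ be the vertex near $\phi^ju'$. The sequence $\phi^iu'$ is a pseudo-orbit of $F$ with jumps at most $2\sqrt\delta$. So it stays within $C^l\sqrt\delta\le\rho$ of $F^{i-j}u_*$. Therefore
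$$
 |w_i-F^{i-j}u_*|\le3\rho,\qquad 0\le i\le l .
$$
There are at most $\exp(Cn^{3\kappa})$ pairs $(j,u_*)$. It remains to cover $[0,L)$ by $O(L/l)=O(n^{1-6\kappa})$ intervals of length $l$. \qed

\subsection{Lemma on expansion in a tube}

\begin{lem}\label{tube}
In any tube, the points with $\|DF^L\|\ge c\exp(n^{1-2\kappa})$ have measure at most $\exp(-\frac12n^{1-2\kappa})$.
\end{lem}

{\it Proof}. Write $F^L$ as a composition of $k=O(n^{1-3\kappa})$ iterates, each of length at most $n^{2\kappa}$. In local angular coordinates each factor is holomorphic and bounded in the ball of radius $\exp(-Cn^{2\kappa})$ around the corresponding point $u_j$.

Replace each factor by its Taylor polynomial of degree $n$. On a ball of radius $C\rho$ the error is at most $\exp(-n^{1+2\kappa})$ in $C^1$. The errors are amplified by at most $e^{CL}$. Hence on the tube the composition $\Phi$ of these polynomials is bounded, and $\|D\Phi-DF^L\|\le1$.

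On a line parallel to a coordinate axis, each component of $\Phi$ is either constant or takes every value at most $n^k$ times. So the integral of $\|D\Phi\|$ over the tube is at most $Cn^k$. Since $k\ln n=o(n^{1-2\kappa})$, Chebyshev's inequality gives the result. \qed

\subsection{Lemma on the metric}

\begin{lem}\label{metric}
There is a smooth metric $e^{2u}|dq|^2$ on $\mT^2$ which is rotationally symmetric in a disc, satisfies (\ref{cap}) with $\ph$ analytic near $0$, and has negative curvature outside the cap.
\end{lem}

{\it Proof}. Put $\ph^2=1+\psi^3$, where $\psi'=\frac23\sqrt{1+\psi^3}$ and $\psi(0)=0$. Then $\ph'=\psi^2$, which gives (\ref{cap}). The curvature is $-\frac43\psi$, negative for $r>0$. At the point where $\ph=0$ the function $\ph$ is odd and has slope $1$, so the cap closes smoothly.

Let $u_1$ be the function on $\mT^2$ whose Laplacian is $1/(2\pi)$ minus $2\pi$ times the delta function at $0$. By the symmetry of the square, with $R=|q|$,
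$$
 u_1=-\ln R+R^2/(8\pi)+\mbox{const}+O(R^4),
$$
and the last term is harmonic. Cut it off in a small disc. The Laplacian stays positive away from $0$, so the metric $e^{2u_1}|dq|^2$ has negative curvature. Near $0$ it is rotationally symmetric, with a profile $\ph=Re^{u_1}$ satisfying $\ph',\ph''>0$.

Add a constant to $u_1$ so that this profile is at least $2$. Choose a point on it, and a point with small $r>0$ on the first profile where the slope is smaller. Join the germs at these points by a smooth function with $\ph''>0$, on an interval of suitable length. The resulting disc is rotationally symmetric. It is therefore conformal to the round disc that it replaces, via $dR/R=dr/\ph$. \qed

\subsection{Lemma on the cubic oscillator}

Let $F_E=\eta^2/2-\xi^3/3+E\xi$. Let ${\cal K}$ be the set of pairs $(\zeta,E)\in[-1,-\frac12]\times[0,\frac14]$ with $\zeta=-1$, $\zeta=-\frac12$ or $E=\frac14$. In this lemma the cone is $\{\delta\xi\,\delta\eta\ge0\}$, and the sector is $\{\xi\ge2\sqrt E,\ \frac12\le\eta\xi^{-3/2}\le1\}$.

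\begin{lem}\label{cubic}
{\rm(i)} Let $(\zeta,E)\in{\cal K}$ be different from $(-1/\sqrt3,1/4)$. The solution starting at $(1,\zeta)$ reaches an interior point of the sector with $\xi<2$, and preserves the cone strictly.

{\rm(ii)} Let $\widetilde F$ be close to $F_{1/4}$ in $C^5$. Consider a solution starting near $(1,-1/\sqrt3)$, whose energy differs from that of the saddle by $\Delta_0\ne0$. In a time $O(|\ln|\Delta_0||)$ it comes near the interior point $(2,3/\sqrt2)$ of the sector. Each unit vector of the cone goes to a vector of the cone of length at least $1$, at an angle at least $c$ from the boundary.
\end{lem}

{\it Proof}. (i) The saddle is at $\xi=a=\sqrt E$. The energy of our solution, counted from the saddle, is
$$
 \zeta^2/2-1/3+E-\tfrac23E^{3/2}.
$$
On ${\cal K}$ it vanishes only at the excluded pair. So the solution turns and comes back to $(1,-\zeta)$. Immediately afterwards it is in the interior of the sector.

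We have $\frac d{dt}(\delta\xi\,\delta\eta)=\delta\eta^2+2\xi\,\delta\xi^2>0$ for $\xi>0$. It remains to consider an arc in $\{\xi\le a\}$, if there is one. Let $a-\xi_1$ be its turning point; $\xi_1>3a$ increases with the energy. The duration of the arc is
$$
 T=\sqrt2\int_0^1\Big(\frac{\xi_1}3(1-\sigma^3)-a(1-\sigma^2)\Big)^{-1/2}d\sigma,
$$
a decreasing function of the energy.

At both ends of the arc $\dot\eta=0$. So in time--energy coordinates $\delta\xi\,\delta\eta=\delta t\,\delta F_E$ there. The passage replaces $\delta t$ by $\delta t-T'\delta F_E$, and hence does not decrease this form.

(ii) The solution passes the saddle once or twice and leaves along the outgoing separatrix. In Morse coordinates near the saddle, $\Delta_0=u_1u_2$ and the area form is $\omega\,du_1\wedge du_2$, where $\omega$ is a positive $C^1$ function.

Each passage takes the time $\int\omega\,du_1/|u_1|$, the integral being along the hyperbola. Splitting it at $|u_1|=|\Delta_0|^{1/2}$, we see that the time is $O(|\ln|\Delta_0||)$ and that its derivative in $\Delta_0$ is
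$$
 -\omega(0)/\Delta_0+O(|\Delta_0|^{-1/2}).
$$
The other arcs contribute bounded smooth terms. Thus the total time $T$ from $\xi=1$ to $\xi=2$ satisfies $|T'|\ge c/|\Delta_0|$.

A unit vector $v$ is mapped to $-T'\,d\widetilde F(v)\,X_{\widetilde F}+O(1)$. At the initial point both components of $d\widetilde F$ are negative, so $|d\widetilde F(v)|\ge c$ on the cone. At the final point both components of $X_{\widetilde F}$ are positive. For small $|\Delta_0|$ the statement follows. \qed

\end{document}
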